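# Instantons on compact quaternionic Kähler manifolds: finiteness in negative curvature and the ADHM theorem for ℍPⁿ

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a compact quaternionic Kähler manifold of negative scalar curvature and dimension at least 8, every bundle carries only finitely many instantons up to gauge equivalence. On $\mathbb{HP}^n$ we classify all unitary instantons, of every rank and topological type, by explicit matrix equations. The main step is a Hodge–Riemann theorem for modules over an exterior algebra. We deduce the sharp linear inequalities for the Chern character of an instanton, and a stable Atiyah–Jones theorem in every dimension $4n$.

## 1. Introduction

Let $M^{4n}$ be a Riemannian quaternionic Kähler manifold. Call a bilinear form $T$ on $TM$ *invariant* if $T(IX,IY)=T(X,Y)$ for every complex structure $I$ in the quaternionic structure. An *instanton* is a connection with compact structure group and invariant curvature. Unless stated otherwise, it is a unitary connection on a Hermitian bundle. Instantons are Yang–Mills connections, and on compact $M$ their energy depends only on the bundle [MS, GP].

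Devchand, Pontecorvo and Spiro [DPS] parametrise *local* instantons by prepotentials. They also put them in a form resembling the ADHM construction, with smooth matrix functions subject to differential equations. Their stated goal is the moduli space on compact manifolds. The global results known to me are the following.

* On $\mathbb{HP}^1=S^4$, every instanton comes from a three-term monad [ADHM].
* That construction extends to $\mathbb{HP}^n$ [CGK, MS], and Kametani and Nagatomo [KN] proved it complete under a hypothesis on the Chern classes. For $n\ge2$ it misses many instantons, including homogeneous ones.
* On the Wolf spaces there are vanishing theorems [NN], and moduli or rigidity theorems for particular bundles [Ni, Na1, Na2].
* In negative curvature, part (1) of Theorem A below is known for functions [SW]. I know of no general result there on instanton moduli.

### Negative curvature

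**Theorem A.** *Let $M^{4n}$, $n\ge2$, be compact, connected and quaternionic Kähler, with scalar curvature $s<0$.*

1. *For every instanton, each nonzero eigenvalue of $\nabla^*\nabla$ on sections is at least $|s|/(2(n+2))$.*
2. *Every infinitesimal deformation of an instanton is an infinitesimal gauge transformation.*
3. *For every compact Lie group $G$, each principal $G$-bundle on $M$ carries only finitely many instantons up to gauge equivalence.*

### Quaternionic projective space

Let $V=\mathbb H^{n+1}$, $n\ge1$, regarded as a Hermitian space with an antiunitary map $j$ satisfying $j^2=-1$. A point of $\mathbb{HP}^n$ is a plane $H=\langle z,jz\rangle$. Choose an orthonormal quaternionic basis $v_0,\dots,v_n$. The element $\omega=\sum v_a\wedge jv_a$ does not depend on this choice.

**Definition.** An *ADHM datum* is a finite-dimensional graded Hermitian space $P=\bigoplus_{i=-n}^nP_i$ with operators $\delta_v:P_i\to P_{i+1}$, complex linear in $v\in V$, such that
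$$\delta_v^2=0,\qquad [L^*,\delta_v]=\delta_{jv}^*,\qquad [L,L^*]=\eta. \tag{1}$$
Here $L=\sum_a\delta_{v_a}\delta_{jv_a}$, and $\eta$ multiplies $P_i$ by the integer $i$. The datum is *regular* if, for all $z\ne0$, the complex $(P,\delta_z)$ is exact in nonzero degrees.

For $n=1$ these are the classical ADHM equations in normalised form.

Write $K(\mathbb{HP}^n)=\mathbb Z[t]/(t^{n+1})$, where $2-t$ is the class of the tautological bundle.

**Theorem B.** *For a regular datum, the space*
$$E(P)_H=\{p\in P_0:\ \delta_zp=\delta_z^*p=0\},\qquad 0\ne z\in H,$$
*depends only on $H$. With the connection given by orthogonal projection from $P_0$, the bundle $E(P)$ is an instanton. Every instanton on $\mathbb{HP}^n$ arises in this way, from a regular datum that is unique up to unitary isomorphism.*

*If $[E(P)]=\sum a_mt^m$, then*
$$\dim P_i=\sum_m a_m\binom{2m}{m+i}. \tag{2}$$
*The moduli space of instantons with this $K$-class is homeomorphic to $\mathcal S^{\rm reg}/\prod_iU(P_i)$. Here $\mathcal S$, the solution set of (1), is a compact real algebraic set, and $\mathcal S^{\rm reg}$ is its open subset of regular data.*

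**Corollary C.** *The class of an instanton satisfies $a_m\ge0$ for all $m$, and $a_m=0$ implies $a_{m+1}=0$. The closed convex cone spanned by instanton classes is the whole orthant $\{a_m\ge0\}$. An instanton comes from a three-term datum exactly when $a_2=0$.*

Let $N$ be the instanton with fibres $H^\perp\subset V$, and put $\Theta=\bigoplus_{p=0}^n\bigwedge^pN$. Let $\mathcal I(E)$ be the space of instanton connections on a Hermitian bundle $E$, with the $C^\infty$ topology.

**Theorem D.** *Let $E$ be any Hermitian bundle on $\mathbb{HP}^n$. Then $\mathcal I(E\oplus\Theta^{\oplus l})$ is nonempty for large $l$. Every map from a sphere into this space becomes null-homotopic after adding further copies of $\Theta$.*

Thus, although the equations are overdetermined for $n\ge2$, instantons have stably the weak homotopy type of the space of all connections. For stable results on $S^4$, see [BS] and its references.

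By the recently announced proofs of the LeBrun–Salamon conjecture [OAI, HLW], the remaining compact manifolds with $n\ge2$ and $s\neq0$ are the other Wolf spaces. I do not treat them, and those proofs are not used here.

## 2. Proof of Theorem A

Put $\nu=s/(4n(n+2))$. Let $e_i$ be a local orthonormal frame and $I_1,I_2,I_3$ a local quaternionic frame. The curvature $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ is a multiple of that of $\mathbb{HP}^n$ plus a tensor of hyperkähler type [Bes, Ch. 14]. Hence, for $I=I_\alpha$,
$$\begin{gathered}\sum_iR(e_i,Y)e_i=-(n+2)\nu Y,\qquad \sum_iR(e_i,Y)Ie_i=-n\nu IY,\\ \sum_iR(e_i,Ie_i)=-2n\nu I.\end{gathered}\tag{3}$$

The key is an estimate in which the curvature $F$ of the instanton cancels completely.

**Proposition 2.1.** *Let $(E,A)$ be an instanton, and let $a\in\Omega^1(E)$ have $d_Aa$ invariant. Then*
$$\|d_A^*a\|^2\ge\lambda\|a\|^2,\qquad \lambda=-2n\nu=\frac{|s|}{2(n+2)}.$$

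*Proof.* Set $T(X,Y)=(\nabla_Xa)(Y)$. The parallel operator $\sigma T=\sum_\alpha T(I_\alpha\cdot,I_\alpha\cdot)$ equals $3$ on invariant tensors and $-1$ on their orthogonal complement. Write $T=T_0+T_1+T_2$, where $T_0$ is symmetric and invariant, $T_1$ is skew, and $T_2$ is symmetric with $\sigma T_2=-T_2$. By hypothesis $T_1$ is invariant.

We use real $L^2$ inner products. Put $t_k=\|T_k\|^2$ and
$$\Phi=\int\sum_{i,k}\langle F(e_i,e_k)a(e_i),a(e_k)\rangle.$$
We claim that
$$\begin{aligned}
\langle T,T^{t}\rangle&=t_0-t_1+t_2&&=\|d_A^*a\|^2-\Phi-(n+2)\nu\|a\|^2,\\
\langle T,\sigma T^{t}\rangle&=3t_0-3t_1-t_2&&=3\Phi+3n\nu\|a\|^2,\\
\langle T,\sigma T\rangle&=3t_0+3t_1-t_2&&=3n\nu\|a\|^2.
\end{aligned}$$
After integration by parts, the three left sides are $-\int\sum\langle a(e_k),\,\cdot\,\rangle$ applied respectively to
$$(\nabla^2_{e_i,e_k}a)(e_i),\qquad(\nabla^2_{e_i,I_\alpha e_k}a)(I_\alpha e_i),\qquad(\nabla^2_{e_i,I_\alpha e_i}a)(I_\alpha e_k).$$
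Now use (3) and the Ricci identity
$$(\nabla^2_{X,Y}a-\nabla^2_{Y,X}a)(Z)=F(X,Y)a(Z)-a(R(X,Y)Z).$$
Interchanging the derivatives gives the first line.

For the other two lines, note that $\sum_i\beta(e_i,Ie_i)=0$ for every invariant 2-form $\beta$. In the second line, the interchanged term therefore vanishes, because the skew part of $\nabla_XT$ is invariant. The $F$-term is computed from $F(e_i,Ie_k)=-F(Ie_i,e_k)$. In the third line, $\sum_i\nabla^2_{e_i,Ie_i}$ is half a sum of commutators, and its $F$-term vanishes. This proves the claim.

Add the three lines with coefficients $3,1,2$ and divide by $3$:
$$4t_0=\|d_A^*a\|^2+2(n-1)\nu\|a\|^2.$$
Since $\operatorname{tr}T_0=-d_A^*a$, we have $4t_0\ge\frac1n\|d_A^*a\|^2$. As $n>1$, the proposition follows. ∎

For any section $\phi$, the form $d_A\nabla\phi=F\phi$ is invariant. Taking $a=\nabla\phi$ with $\phi$ an eigensection proves part 1.

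An infinitesimal deformation is a 1-form $a$ with values in the adjoint bundle and with $d_Aa$ invariant. After subtracting some $d_A\phi$, it satisfies $d_A^*a=0$, and so it vanishes. This proves part 2.

For part 3 we argue as for representations of a group with property (T). First let $G=U(r)$, and suppose that $A_1,A_2,\dots$ are pairwise inequivalent instantons on $E$. They are Yang–Mills connections of equal energy. The Uhlenbeck–Nakajima theorem [Nk] gives a closed set $\Sigma$ of finite $(4n-4)$-dimensional Hausdorff measure, and a subsequence converging smoothly modulo gauge on each compact subset of $M\setminus\Sigma$.

The set $\Sigma$ has zero capacity. So there is a cutoff $0\le\chi\le1$, supported in $M\setminus\Sigma$, which equals $1$ on at least half the volume and has $\|d\chi\|_{L^2}$ as small as we wish.

For large $i\neq k$ in the subsequence, there is a unitary section $u$ of the instanton $\operatorname{Hom}((E,A_i),(E,A_k))$ over $\operatorname{supp}\chi$ with $\nabla u$ uniformly small. We can therefore arrange that
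$$\|\nabla(\chi u)\|^2<\tfrac12\lambda\operatorname{vol}M.$$
By part 1, there is a global parallel section $u_0$ with $\|\chi u-u_0\|^2<\frac12\operatorname{vol}M$. At some point where $\chi=1$, we then have $|u-u_0|<1$ in the Hilbert–Schmidt norm. Thus $u_0$ is invertible there, and hence everywhere. Its unitary part is a gauge equivalence, a contradiction.

For general $G\subset U(r)$, fix a $U(r)$-instanton and let $K$ be the closure of its holonomy group. Its parallel reductions to $G$ are the points of the compact manifold $(U(r)/G)^K$. Points in one orbit of the centraliser of $K$ give isomorphic $G$-connections. These orbits are open, since taking $K$-invariants preserves surjectivity of $\mathfrak u(r)\to T_y(U(r)/G)$. Hence there are finitely many. ∎

## 3. From ADHM data to instantons

From now on $M=\mathbb{HP}^n$. Its twistor space is the space $\mathbb P(V)$ of complex lines in $V$.

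A unitary connection on $E$ is an instanton exactly when its pullback has curvature of type $(1,1)$ [MS]. The pullback is then a holomorphic bundle $\mathcal E$, the *Ward bundle*. We use two elementary facts.

* **(W1)** Holomorphic maps of Ward bundles are exactly the pullbacks of parallel maps. Indeed, a holomorphic section is constant on twistor lines, and the resulting section on $M$ is killed by $\nabla^{0,1}$ for both $I$ and $-I$. By polar decomposition, instantons with isomorphic Ward bundles are unitarily isomorphic.
* **(W2)** If $\mathcal A\subset\mathcal B$ are holomorphic subbundles of a trivial Hermitian bundle, the Chern connection of $\mathcal B/\mathcal A$ is the projected connection on $\mathcal B\cap\mathcal A^\perp$.

A *module* will mean a finite-dimensional graded $\bigwedge V$-module $P$, with $v$ acting by $\delta_v$. It defines a complex $C(P)$ on $\mathbb P(V)$ with terms $P_i\otimes\mathcal O(i)$ and differential $\delta_z$. Regularity is defined as before. For regular $P$, the cohomology of $C(P)$ is a vector bundle $\mathcal E(P)$ in degree $0$.

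Let $P$ be an ADHM datum, and let braces denote anticommutators. Applying $[L^*,\cdot]$ to $\{\delta_u,\delta_v\}=0$ shows that
$$\{\delta_u,\delta_{jv}^*\}\ \text{ is bilinear and alternating in }u,v. \tag{4}$$
Hence the Laplacian $\{\delta_z,\delta_z^*\}$ depends linearly on $z\wedge jz$. Its kernel therefore depends only on $H=\langle z,jz\rangle$. If $P$ is regular, (W2) shows that $E(P)$ is an instanton with Ward bundle $\mathcal E(P)$.

The next two sections prepare the converse.

## 4. The module of an instanton

### Vanishing

The following proposition is essentially the vanishing theorem of Nagatomo and Nitta [NN]. We need its borderline cases, so we give a proof.

**Proposition 4.1.** *Let $\mathcal E$ be a Ward bundle with $H^q(\mathcal E(k))\neq0$. Then either $q\le n$ and $k+q\ge0$, or $q\ge n+1$ and $k+q\le-1$.*

*Proof.* Let $J$ be the standard real skew $2n\times2n$ matrix with $J^2=-1$. In a suitable unitary basis $u_+,u_-,u_1,\dots,u_{2n}$ of $V$, the algebra $\mathfrak{sp}(V)$ contains the following operators, which vanish on the basis vectors not listed:
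$$eu_-=u_+,\qquad X_au_a=u_+,\qquad X_au_-=\sum_bJ_{ab}u_b.$$
Put $f=e^*$ and $h=[e,f]$. Matrix multiplication gives
$$[X_a,X_b]=-2J_{ab}e,\qquad [f,X_b]^*=\sum_aJ_{ab}X_a. \tag{5}$$

Pull $E$ back to $Sp(n+1)$, and let these matrices act on sections by covariant differentiation along left-invariant fields. Matrix adjoints become formal adjoints. The relations above still hold, because $e,f,h$ are vertical over $M$ and $F(X_a,X_b)=0$.

Under $g\mapsto[gu_+]$, the $(0,1)$ tangent space of $\mathbb P(V)$ is spanned by the $X_a$ and $e$. Declare this basis orthonormal, and let $\theta^a,\tau$ be the dual basis. A $(0,q)$-form with values in $\mathcal E(k)$ is an $Sp(n)$-invariant expression $\alpha+\tau\wedge\beta$. Here $\alpha,\beta$ have degrees $q,q-1$ in the $\theta^a$, and $h$ acts on their coefficients by $k+q$ and $k+q+1$ respectively.

Put $D=\sum\theta^aX_a$ and $\ell=\frac12\sum J_{ab}\theta^a\theta^b$. By (5),
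$$\bar\partial(\alpha,\beta)=(D\alpha+2\ell\beta,\ e\alpha-D\beta),\qquad[\ell^*,D]=[f,D]^*.$$
A harmonic form therefore satisfies
$$D\alpha=-2\ell\beta,\quad D\beta=e\alpha,\quad D^*\alpha=-f\beta,\quad D^*\beta=2\ell^*\alpha.$$
It follows that
$$-2\|\ell\beta\|^2-2\|\ell^*\alpha\|^2=\langle[\ell^*,D]\alpha,\beta\rangle=\langle\alpha,[f,D]\beta\rangle=\|e\alpha\|^2+\|f\beta\|^2.$$
So all four norms vanish.

Now $[e,f]=h$, and $[\ell,\ell^*]=p-n$ in degree $p$. Thus $\alpha\ne0$ forces $q\le n$ and $k+q\ge0$. Likewise $\beta\ne0$ forces $q-1\ge n$ and $k+q+1\le0$. ∎

### The linear complex

By Proposition 4.1, a Ward bundle twisted by $\mathcal O(-n-1)$ has no cohomology. Twisted by $\mathcal O(-n)$, it has only $H^n$.

The Ward bundle $\mathcal N$ of $N$ is the null correlation bundle, and there are exact sequences
$$0\to\textstyle\bigwedge^{p-1}\mathcal N^*\otimes\mathcal O(-1)\to\Omega^p(p)\to\bigwedge^p\mathcal N^*\to0.$$
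Tensor products of instantons are instantons. Hence $H^q(\mathcal E(-n)\otimes\Omega^p(p))$ vanishes unless $q=n$ and $p\le2n$. Beilinson's spectral sequence [Be]
$$E_1^{-p,q}=H^q(\mathcal E(-n)\otimes\Omega^p(p))\otimes\mathcal O(-p)\ \Longrightarrow\ \mathcal E(-n)$$
therefore has a single row. This gives $\mathcal E\cong\mathcal E(P)$ for the regular module
$$P_i=H^n(\mathcal E\otimes\Omega^{n-i}(-i)),\qquad -n\le i\le n, \tag{6}$$
in which $\delta_z$ is induced by the contraction $\iota_z$.

Call a module *short* if it lies in degrees $[-n,n]$, where $\dim_{\mathbb H}V=n+1$.

**Lemma 4.2.** *Let $P,P'$ be regular modules, with $P'$ short.*

*(a) If $P$ is also short, module maps $P'\to P$ correspond bijectively to holomorphic maps $\mathcal E(P')\to\mathcal E(P)$.*

*(b) Every isomorphism $\mathcal E(P')\to\mathcal E(P)$ is induced by a split injection $P'\to P$ with free cokernel.*

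*Proof.* (a) There are no higher Ext groups among $\mathcal O(-n),\dots,\mathcal O(n)$. So morphisms $C(P')\to C(P)$ in the derived category are chain maps modulo homotopy. Chain maps are module maps. Homotopies vanish because $H^0(\mathcal O(-1))=0$.

(b) By [BGG], $C$ is an equivalence from the category of modules, modulo maps factoring through free modules, to $D^b(\mathbb P(V))$. Lift the isomorphism and its inverse to module maps. By (a), their composite on $P'$ is the identity. The complementary summand has acyclic complex, so it is free. ∎

### The invariant form

A *Hermitian module* is a module with a nondegenerate sesquilinear form $B$, linear in the first variable and pairing $P_i$ only with $P_{-i}$, such that
$$B(\delta_va,b)=B(a,\delta_{jv}b),\qquad B(b,a)=(-1)^i\,\overline{B(a,b)}\quad(a\in P_i). \tag{7}$$

Let $P^\vee$ be the graded antidual of $P$, with $(\delta_v\phi)(b)=\phi(\delta_{jv}b)$. Forms satisfying the first identity in (7) are the same as module maps $P\to P^\vee$. Moreover $\mathcal E(P^\vee)=\mathcal E(P)^\vee$, where $\mathcal E^\vee_{[z]}$ is the antidual of $\mathcal E_{[jz]}$. So Lemma 4.2(a) gives:

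> (∗) On a short regular module, forms satisfying the first identity in (7) correspond bijectively to holomorphic maps $\mathcal E(P)\to\mathcal E(P)^\vee$.

For a Ward bundle, the metric of $E$ gives an isomorphism $\mathcal E\to\mathcal E^\vee$. Hence the module (6) has a nondegenerate form $B$ satisfying the first identity. The form $(-1)^i\overline{B(b,a)}$ satisfies that identity too, and induces the same map. By (∗) it equals $B$. Thus (6) is a Hermitian module.

**Definition.** A short Hermitian module is *admissible* if, for each quaternionic line $H$, it has a $B$-orthogonal decomposition into $\bigwedge H$-modules
$$P=T\oplus F,\qquad T\subset P_0,\quad B|_T>0,\quad F\text{ free}. \tag{8}$$

An admissible module is regular. For a short regular Hermitian module, Lemma 4.2(b) applied over $H$ shows that admissibility is equivalent to the following condition: $\mathcal E(P)$ is trivial on each line $\mathbb P(H)$, and the induced form on its sections there is positive definite. In particular, (6) is admissible.

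## 5. The Hodge–Riemann relations

The form $B$ is indefinite in general. We now extract from it a positive inner product for which (1) holds.

Consider a graded space $P$ with a nondegenerate form $B$ that pairs opposite degrees and satisfies the second identity in (7). Let $L$ be a $B$-skew operator of degree $2$. Call $a\in P_{-i}$, $i\ge0$, *primitive* if $L^{i+1}a=0$. We consider two conditions.

* **(HL)** $L^i:P_{-i}\to P_i$ is bijective for all $i\ge0$.
* **(HR)** HL holds, and $B(L^ia,a)>0$ for all nonzero primitive $a\in P_{-i}$.

Under HL there is a unique operator $L^-$ of degree $-2$ with $[L,L^-]=\eta$. By uniqueness it is $B$-skew. The Weyl element $w=\exp\frac\pi2(L-L^-)$ thus preserves $B$. For primitive $a\in P_{-i}$,
$$w\,\frac{L^ka}{k!}=(-1)^k\frac{L^{i-k}a}{(i-k)!}.$$
Hence HR holds exactly when
$$(a,b):=B(wa,b) \tag{9}$$
is a positive definite Hermitian form. So HR is preserved by tensor products. It is also an open condition, and it is constant in connected families satisfying HL.

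In a Hermitian module, each operator $L_v=\delta_v\delta_{jv}$ is $B$-skew and commutes with every $\delta_u$. Call $\omega\in\bigwedge^2V$ *positive* if $\omega=\sum v_a\wedge jv_a$ for some quaternionic basis. Positive elements correspond to quaternionic Hermitian metrics on $V$, so they form a connected set. Their images in $\bigwedge^2(V/H)$ are positive.

**Theorem 5.1.** *On an admissible module, the action $L$ of every positive $\omega$ satisfies HR.*

The induction follows the pattern of [Mc, dCM]. It rests on the following reduction of dimension.

**Lemma 5.2.** *Let $P$ be admissible, $n\ge1$, and $H=\langle v,jv\rangle$. Put*
$$\bar P=P/\ker L_v,\qquad\bar B(a,b)=B(L_va,b),$$
*and give the image of $P_i$ degree $i+1$. Then $\bar P$ is an admissible module over $\bigwedge(V/H)$.*

*Proof.* Since $L_v\delta_u=0$ for $u\in H$, the space $\bar P$ is a module over $\bigwedge(V/H)$. It lies in degrees $[-n+1,n-1]$. The form $\bar B$ is nondegenerate and satisfies (7).

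It remains to check (8) for a quaternionic line $W/H$, where $W\subset V$ is a quaternionic plane. We use the four-dimensional ADHM theorem in its twistor form [ADHM, At]. It concerns a bundle on $\mathbb P(W)$ with an isomorphism $\mathcal E\to\mathcal E^\vee$, trivial and positive on all twistor lines. It says that such a bundle is the cohomology of a monad
$$K\xrightarrow{\ \alpha_z\ }K'\xrightarrow{\ \alpha_{jz}^*\ }K$$
of positive definite Hermitian spaces, with the pairing induced by that of $K'$.

Apply this to $\mathcal E(P)|_{\mathbb P(W)}$, and call the resulting $\bigwedge W$-module $P'$. It is Hermitian: take the inner product on $P'_0\times P'_0$ and on $P'_1\times P'_{-1}$, and its negative on $P'_{-1}\times P'_1$.

Lemma 4.2(b) embeds $P'$ in $P$ over $\bigwedge W$ with free cokernel. By (∗), the embedding preserves the forms. Hence $P=P'\oplus F'$ orthogonally, with $F'$ free over $\bigwedge W$.

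The image of $F'$ in $\bar P$ is free over $\bigwedge(W/H)$. The image of $P'$ is $K$ in degree $0$, and there $\bar B(k,k)=\|\alpha_{jv}k\|^2>0$ for $k\neq0$. ∎

**Proof of Theorem 5.1.** We induct on $n$. For $n=0$ we have $P=T$, and there is nothing to prove. Let $n\ge1$.

*Step 1. If $k\le0$ and $b\in P_k$ lies in $\operatorname{im}\delta_z$ for all $z\ne0$, then $b=0$.*

The element $b$ is a section of the image subbundle in $P_k\otimes\mathcal O$. By regularity, this subbundle has a finite left resolution by the bundles $P_{k-l}\otimes\mathcal O(-l)$ with $1\le l\le n$. These have no cohomology, so the subbundle has no nonzero sections.

*Step 2. HL holds for every positive $\omega$.*

Suppose $a\in P_{-i}$, $i\ge1$, and $L^ia=0$. For any $v\ne0$, the image $\bar a\in\bar P_{-i+1}$ is primitive. By Lemma 5.2 and induction,
$$B(L_vL^{i-1}a,a)=\bar B(L^{i-1}\bar a,\bar a)\ge0,$$
with equality only if $L_va=0$.

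Sum over a quaternionic basis that is orthonormal for the metric of $\omega$. The sum is $B(L^ia,a)=0$. Every unit vector belongs to such a basis, so $L_va=0$ for all $v$. By polarisation, $\delta_u\delta_va=0$ for all $u,v$.

Put $b=\delta_va$. We claim that $b\in\operatorname{im}\delta_z$ for all $z\ne0$. For $i\ge2$ this follows from regularity. For $i=1$, write $b=b_T+b_F$ as in (8), with $H=\langle z,jz\rangle$. Since $H$ kills $b_F$ and $F$ is free, $b_F\in L_zF$. In particular $B(b_F,b_F)=0$. Therefore
$$B(b_T,b_T)=B(b,b)=B(a,\delta_{jv}\delta_va)=0.$$
So $b_T=0$, which proves the claim.

Step 1 now gives $\delta_va=0$ for all $v$. By regularity and Step 1 again, $a=0$. As $\dim P_i=\dim P_{-i}$, HL follows.

*Step 3. HR holds.*

By Step 2 and connectedness, it suffices to treat one positive element. Put $v=v_0$ and $L'=\sum_{a\ge1}L_{v_a}$. We prove HR for $\epsilon^{-2}L_v+L'$ with $\epsilon>0$ small.

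The filtration $P\supset\ker L_v\supset\operatorname{im}L_v$ is preserved by $L'$, and $(\operatorname{im}L_v)^\perp=\ker L_v$. Choose a graded splitting $P=G_{-1}\oplus G_0\oplus G_1$ with $G_1=\operatorname{im}L_v$ and $G_0\oplus G_1=\ker L_v$. Then $B(G_k,G_l)=0$ for $k+l>0$.

Pull back the pair $(\epsilon^{-2}L_v+L',B)$ by the map that multiplies $G_k$ by $\epsilon^{-k}$. As $\epsilon\to0$, it converges to the pair $(L_v+\operatorname{gr}L',\operatorname{gr}B)$ on the associated graded space. By openness, it suffices to prove HR for this limit. The limit is the orthogonal sum of two parts.

* The part $\operatorname{gr}_{-1}\oplus\operatorname{gr}_1$ is $\bar P\oplus L_v\bar P$, with $B(L_va,b)=\bar B(a,b)=-B(a,L_vb)$. This is the tensor product of $(\bar P,L',\bar B)$ with the two-dimensional HR space in degrees $\pm1$. It satisfies HR by induction.
* By (8), $\operatorname{gr}_0=T\oplus\delta_v\bar P\oplus\delta_{jv}\bar P$. By (7),
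$$B(\delta_va,\delta_vb)=B(\delta_{jv}a,\delta_{jv}b)=\bar B(a,b),\qquad B(\delta_va,\delta_{jv}b)=0.$$
So the last two summands are orthogonal copies of $(\bar P,L',\bar B)$. Their orthogonal complement $T$ is stable under $\operatorname{gr}L'$, lies in degree $0$, and is positive.

Both parts satisfy HR. ∎

## 6. Proofs of Theorem B and Corollary C

**Existence.** Given an instanton $E$, take the admissible module (6) and the standard $\omega$. By Theorem 5.1, (9) is a positive inner product, and the $P_i$ are mutually orthogonal.

From $wLw^{-1}=-L^-$ we get $(La,b)=(a,L^-b)$. Thus $L^*=L^-$ and $[L,L^*]=\eta$.

Since $[L,\delta_v]=0$ and $[\eta,\delta_v]=\delta_v$, the operator $\delta_v$ is a highest weight vector of weight $1$ in $\operatorname{End}P$. Hence $w[L^-,\delta_v]w^{-1}=\delta_v$, and
$$([L^*,\delta_v]a,b)=B(\delta_vwa,b)=B(wa,\delta_{jv}b)=(a,\delta_{jv}b).$$
So $P$ is a regular ADHM datum. By §3, the Ward bundle of $E(P)$ is $\mathcal E(P)\cong\mathcal E$. By (W1), $E(P)\cong E$.

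**Uniqueness.** If $E(P)\cong E(P')$, Lemma 4.2(a) gives a module isomorphism $\phi:P\to P'$. It intertwines $L$ and $\eta$, hence $L^*$, and hence, by (1), all the $\delta_v^*$. Therefore $\phi^*$ is a module map, and $\phi(\phi^*\phi)^{-1/2}$ is a unitary isomorphism of data.

**Dimensions.** Put $x=[\mathcal O(1)]$. The class $t$ pulls back to $2-x-x^{-1}$, and $x^{-n},\dots,x^n$ are linearly independent in $K(\mathbb P(V))$. So
$$\sum_i(-1)^i\dim P_i\,x^i=\sum_ma_m(2-x-x^{-1})^m \tag{10}$$
as Laurent polynomials. This is (2).

**Compactness.** Expanding $[L,L^*]$ by (1) gives
$$\eta=\sum_a(\delta_{v_a}\delta_{v_a}^*-\delta_{jv_a}^*\delta_{jv_a}).$$
Add the same identity for the basis $jv_a$. This gives $2\eta=\sum_u[\delta_u,\delta_u^*]$, where $u$ runs over all the $v_a$ and $jv_a$. Multiplying by $\eta$ and taking traces yields
$$\sum_u\|\delta_u\|^2=2\sum_i i^2\dim P_i.$$
So $\mathcal S$ is compact. Regularity is open because $\mathbb P(V)$ is compact.

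**Continuity.** The projector onto $E(P)$ depends continuously on the regular datum. Conversely, let the instanton vary continuously. The bundles in (6) have cohomology in only one degree, so its dimension is constant. Harmonic projections and Green operators $\mathsf G$ therefore vary continuously, and so does $\delta$.

Beilinson's isomorphism $\mathcal E(P)\to\mathcal E$ also varies continuously. Up to sign, it sends a class with harmonic representative $\alpha$ to $((\bar\partial^*\mathsf G\,\iota_z)^n\alpha)(z)$. By (∗), $B$ is the unique solution of a linear system with continuous coefficients. So $B$, and with it (9), varies continuously. This proves Theorem B. ∎

**Proof of Corollary C.** Formula (10) defines numbers $a_m$ for every admissible module. By (8), $a_0=\dim T\ge0$, and $\bar P$ has the numbers $(a_1,\dots,a_n)$. If $a_0=0$, then $\mathcal E(P)=0$, so $P=0$ by Lemma 4.2(a). Iterating Lemma 5.2 proves the first assertion. The last assertion then follows from (2).

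For the cone, let $E_\mu$ be the instanton associated with $N$ by the representation of $Sp(n)$ of highest weight $\mu$. Put $y=k+n+1$. The Borel–Weil–Bott theorem and Weyl's dimension formula give
$$\chi(\mathcal E_\mu(k))=c_\mu\,y\prod_{i=1}^n\bigl(y^2-(\mu_i+n+1-i)^2\bigr),\qquad c_\mu>0.$$
Take $\mu=(d,\dots,d,0,\dots,0)$ with $m$ entries equal to $d$, and let $d\to\infty$. After positive rescaling, this polynomial tends to $(-1)^m\binom{y+n-m}{2(n-m)+1}$. That is the Hilbert polynomial of $t^m=(-1)^mx^m(1-x^{-1})^{2m}$. Hilbert polynomials determine $K$-classes on $\mathbb P(V)$, so each $t^m$ lies in the closed cone. ∎

## 7. Proof of Theorem D

### Auxiliary instantons

Let $Q$ be a module with a positive inner product, orthogonal grading, and operators $D_v$ satisfying (4). Suppose $(Q,D_z)$ is exact in negative degrees for all $z\ne0$. For $i\le0$ put
$$Y_i(Q)_H=Q_i\cap\ker D_z^*\cap\ker D_{jz}^*\ \cong\ Q_i/HQ_{i-1}.$$
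We claim that $Y_i(Q)$, with the projected connection, is an instanton depending continuously on $D$.

By exactness, the rank of $D_z:Q_{i-1}\to Q_i$ is determined by the dimensions. By (4), $D_zD_z^*$ commutes with $D_{jz}D_{jz}^*$. So the projector onto $Y_i$ is a product of two smoothly varying projectors, and $Y_i$ is a bundle.

The operator $D_{jz}^*$ is linear in $z$ and anticommutes with $D_z$ and $D_z^*$. It thus induces a holomorphic map $\mathcal Q_i\to\mathcal Q_{i-1}(1)$, where $\mathcal Q_i=Q_i/D_zQ_{i-1}$. The kernel $\mathcal Y_i$ of this map is the pullback of $Y_i$. The claim follows from (W2).

For a regular ADHM datum $P$ we have
$$Y_0(P)\cong E(P)\oplus Y_{-2}(P). \tag{11}$$
Indeed, $[L,\delta_z]=0$ and $[L,\delta_{jz}^*]=\delta_z$, so $L$ induces a holomorphic map $\mathcal Y_{-2}\to\mathcal Y_0$. Also $\mathcal E(P)$ is a holomorphic subbundle of $\mathcal Y_0$. By (8), the induced map $\mathcal Y_{-2}\to\mathcal Y_0/\mathcal E(P)$ is fibrewise $L:\bar P_{-1}\to\bar P_1$. This is bijective by Lemma 5.2 and Theorem 5.1. Now (W1) gives (11).

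### A canonical deformation

On $Q=P\otimes\bigwedge V$, with the total grading, put
$$D_z=\cos\theta\;\delta_z\otimes1+\sin\theta\;(-1)^\eta\otimes(z\wedge\cdot),\qquad0\le\theta\le\pi/2.$$
This satisfies $D_z^2=0$ and (4). Its Laplacian is $\cos^2\theta\,\{\delta_z,\delta_z^*\}+\sin^2\theta\,|z|^2$, which is invertible in negative degrees for every $\theta$. So for $i\le0$, the instantons $Y_i(Q)$ give a deformation
$$\bigoplus_{p=0}^nY_{i-p}(P)\otimes{\textstyle\bigwedge^p}V\ \ \rightsquigarrow\ \ \bigoplus_{p=0}^nP_{i-p}\otimes{\textstyle\bigwedge^p}N. \tag{12}$$

### Families

Let $S$ be a sphere. Consider continuous $S$-families of instantons, allowing the underlying bundle on $S\times M$ to be nontrivial along $S$. Let $\mathcal K(S)$ be the Grothendieck group of such families under direct sum, modulo isomorphism and deformation. By the continuity proved in §6, (11) and (12) hold for families, with the $P_i$ now vector bundles on $S$.

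Consider the maps
$$K(S)^{n+1}\longrightarrow\mathcal K(S)\longrightarrow K(S\times M).$$
The first sends $(G_p)$ to $\sum G_p\otimes\bigwedge^pN$, and the second forgets the connections.

By (12) and ascending induction on $i$, every $[Y_i(P)]$ lies in the image of the first map. By (11) and Theorem B, that map is onto.

Since $\lambda_y(N)=(1+y)^{2n+2}/((1+y)^2-ty)$, the class of $\bigwedge^pN$ is $t^p$ plus lower powers of $t$, for $0\le p\le n$. These classes therefore form a basis of $K(M)$. By the Künneth theorem, the composite map is bijective. Hence
$$\mathcal K(S)\cong K(S\times M). \tag{13}$$

Now let $E$ be any Hermitian bundle. By the basis property and stability of vector bundles in large rank, $E\oplus\Theta^{\oplus l}$ is isomorphic to a sum $\bigoplus_p\mathbb C^{g_p}\otimes\bigwedge^pN$ for large $l$. This proves nonemptiness. We may now assume that $E$ is such a sum, with its standard connection $A_0$.

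Let $\gamma:S\to\mathcal I(E)$ be continuous. By (13), $\gamma\oplus\rho$ deforms to $A_0\oplus\rho$ for some family $\rho$. By (11) and (12) with $i=0$, the family $\rho$ is a summand of one that deforms to $\bigoplus_pP_{-p}\otimes\bigwedge^pN$. Adding complements to the bundles $P_{-p}$ on $S$, we may take $\rho$ to be a constant family $\Theta^{\oplus l}$. Absorb it into $E$.

Trivialise the deformation along its parameter interval. This shows that $\gamma$ is homotopic to a map $b\mapsto g_b\cdot A_0$, where $g$ maps $S$ to the gauge group. The map $g$ defines a class in
$$K^{-1}(S\times M)=\bigoplus_pK^{-1}(S)\,[{\textstyle\bigwedge^p}N].$$
Every bundle on $M$ is a summand of some $\Theta^{\oplus l}$. So after adding further copies of $\Theta$, the map $g$ is homotopic to a map into $\prod_pU(g_p)$. This group fixes $A_0$. Hence $\gamma$ becomes null-homotopic. ∎
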